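\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\vt}{\vartheta}
\newcommand{\curl}{\operatorname{curl}}

\title[Blowup for Euler-$\alpha$]
{Finite time blowup for the Euler-$\alpha$ and second grade fluid equations below $H^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Euler-$\alpha$ (Lagrangian averaged Euler) equation and its viscous counterpart, the equation
of second grade fluids. Both are locally wellposed in $H^s(\R^d)$ for $s>d/2+1$. In 3D we construct an unforced
solution which lies in $H^s$ for every $s<3$ and in $C^{1,\gamma}$ for every $\gamma<1$, and whose gradient blows up
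in finite time. The initial datum is axisymmetric without swirl and has compactly supported potential vorticity.
We show that for such data the exponent $3$ is sharp. In 2D we obtain blowup for every $s<5/2$, although the Euler
equation itself is globally wellposed for $s>2$. The proof adapts the anisotropic deformation and flow decoupling
method of Bourgain and Li, and selects the initial datum by a fixed point argument.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the lifespan of solutions to the following system in dimensions $d=2,3$:
\begin{align}\label{eq}
\begin{cases}
\partial_t v+(u\cdot\nabla)v+\sum_j v_j\nabla u_j+\nabla P=\nu\Delta u,\quad t>0,\ x\in\R^d,\\
v=u-\alpha^2\Delta u,\qquad \nabla\cdot u=0,\\
u\bigr|_{t=0}=u_0.
\end{cases}
\end{align}
Here $u$ is the velocity, $P$ is a modified pressure, $\alpha>0$ is a fixed length and $\nu\ge0$ is the viscosity.
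For $\nu=0$ this is the Euler-$\alpha$ equation of Holm, Marsden and Ratiu \cite{HMR}. It models an ideal fluid
averaged over the scales below $\alpha$, and it is the geodesic equation of the right invariant $H^1$ metric on volume
preserving diffeomorphisms. For $\nu>0$ it is the equation of second grade fluids \cite{DF}. In both cases the energy
$\|u\|_2^2+\alpha^2\|\nabla u\|_2^2$ does not increase. The pressure disappears if one passes to the potential
vorticity $\mathbf q=\curl v$. In 2D it is a scalar and
\begin{align*}
\partial_t\mathbf q+(u\cdot\nabla)\mathbf q=\nu\Delta\curl u,
\end{align*}
while in 3D
\begin{align}\label{q3}
\partial_t\mathbf q+(u\cdot\nabla)\mathbf q=(\mathbf q\cdot\nabla)u+\nu\Delta\curl u.
\end{align}
The transport and stretching terms are those of the Euler equation, but now $u$ is three derivatives smoother than
the transported quantity. For this reason \eqref{eq} is commonly used as a regularization of Euler.

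We recall the part of the theory which is relevant here. Cioranescu and Ouazar \cite{CO} constructed solutions with $H^3$
data, globally in 2D and locally in 3D. When $\nu>0$, small 3D data give global solutions \cite{GGS,CG}.
Marsden, Ratiu and Shkoller \cite{MRS} and Shkoller \cite{Sh00} proved local wellposedness of the inviscid problem in
$H^s$ for all $s>d/2+1$, the same range as for Euler. For the whole space see \cite{Bu,If} and Section \ref{sec:lwp}.
In 2D, Oliver and Shkoller \cite{OS} obtained unique global solutions of the inviscid problem when $\mathbf q_0$ is a
finite measure. In 3D, axisymmetric flows without swirl are global under an extra condition at the axis. With $r$ the
distance to the axis, Busuioc and Ratiu \cite{BR} require $\mathbf q_0/r\in L^2$. Jiu, Niu, Titi and Xin \cite{JNTX}
treat compactly supported $\mathbf q_0/r\in L^p$ with $p>3/2$, and construct weak solutions when $\mathbf q_0/r$ is a
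measure. Whether all the local 3D solutions are global has remained open; see Hou and Li \cite{HL}, where continuation
criteria are proved. To our knowledge, no finite energy solution of \eqref{eq} was known to blow up in any space where the problem is
locally wellposed.

Much more is known for the 3D Euler equation ($\alpha=\nu=0$). Elgindi \cite{El} found axisymmetric blowup without swirl
in $C^{1,\gamma}$ for small $\gamma$. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} gave another construction,
using infinitely many separated vortex regions and working backward from the singular time. Such flows are global for
$\gamma>1/3$ (see \cite{Da}), and the recent preprints \cite{Sh26,Ch} reach this threshold from below. For blowup from
smooth data see \cite{ABC} and the references there. These singularities form at vanishing length scales, where the
Biot--Savart laws for $\alpha=0$ and $\alpha>0$ differ by two derivatives. They therefore do not decide the question
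for \eqref{eq}.

Our starting point is the work of Bourgain and Li \cite{BL} on illposedness of the Euler equation in integer $C^m$ spaces
(see also \cite{BLS}). They place copies of one profile on many dyadic shells. Each copy is harmless at first. After an
anisotropic Lagrangian deformation, all copies contribute with the same sign to a derivative of the velocity at the center,
and the contributions add up. The computation is possible because the flow decouples: the small scales are carried almost
passively by the large ones. We show that for \eqref{eq} this mechanism can sustain itself, and that it then produces a
singularity from data well inside the range of local wellposedness. Informally, the result is as follows.
\medskip

\textbf{Theorem.} Let $d=2,3$, $\alpha>0$ and $\nu\ge0$. Equation \eqref{eq} has solutions which blow up in finite time in
$H^s(\R^d)$ for $\frac d2+1<s<\frac{d+3}2$, and in $C^{1,\gamma}(\R^d)$ for $0<\gamma<1$.
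\medskip

For the precise statements, call $u$ a \emph{strong solution} on a time interval if it is continuous with values in
$H^s$ for some $s>d/2+1$ and satisfies \eqref{eq} in distributions. Strong solutions are determined by their initial
data (Lemma \ref{lem:uniq}).

\begin{thm}[3D case]\label{thm3D}
Let $\alpha>0$ and $\nu\ge0$. For every sufficiently small $T>0$ there is a divergence-free field $u_0$ on $\R^3$,
axisymmetric without swirl, with the following properties.
\begin{enumerate}
\item $u_0\in H^s\cap W^{2,p}$ for all $s<3$ and all $2\le p<\infty$. In particular $u_0\in C^{1,\gamma}$ for all
$\gamma<1$. The potential vorticity $\mathbf q_0$ has compact support.
\item The strong solution of \eqref{eq} exists on $[0,T)$, and $u\in C([0,T);H^s\cap W^{2,p})$ for all such $s$ and $p$.
\item For an absolute constant $C$,
\begin{align}\label{rate}
C^{-1}(T-t)^{-4}\le\partial_1u_1(t,0)\le C(T-t)^{-4},\qquad 0\le t<T.
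\end{align}
Hence there is no strong solution on $[0,T]$ with datum $u_0$.
\end{enumerate}
\end{thm}

\begin{thm}[2D case]\label{thm2D}
Let $\alpha>0$ and $\nu\ge0$. For every sufficiently small $T>0$ there is a divergence-free field $u_0$ on $\R^2$ for
which \textup{(1)--(3)} of Theorem \ref{thm3D} hold, with $s<3$ replaced by $s<5/2$.
\end{thm}

The next result shows that the range $s<3$ in Theorem \ref{thm3D} cannot be enlarged. It needs no condition on
$\mathbf q_0/r$.

\begin{thm}[3D endpoint case]\label{thmG}
Let $\alpha>0$ and $\nu\ge0$. Let $u_0\in H^3(\R^3)$ be divergence-free and axisymmetric without swirl, with
$\mathbf q_0$ compactly supported. Then the strong solution is global, and
$\|u(t)\|_{H^3}\le e^{C(1+t^2)}$ with $C=C(u_0,\alpha)$.
\end{thm}

\begin{rem}
The 2D Euler equation is globally wellposed in $H^s$ for every $s>2$. Thus for $2<s<5/2$ the averaging creates
singularities which the original equation does not have. There is no conflict with \cite{CO,OS}, because our
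$\mathbf q_0$ is not a measure when $d=2$.
\end{rem}

\begin{rem}
If $\nu=0$, then $\epsilon u(\epsilon t,x)$ is again a solution. So the data in Theorems \ref{thm3D} and \ref{thm2D}
can be made arbitrarily small in any of the listed norms, at the price of a later blowup time.
\end{rem}

\begin{rem}
We do not decide whether 3D data in $H^3$, in particular smooth data, can blow up when they are not of the kind covered
by Theorem \ref{thmG}. The range $5/2\le s<3$ in 2D is also left open.
\end{rem}

Let us describe the proof. Take $\alpha=1$, and for the moment $\nu=0$.

\underline{The mechanism of blowup}. Write $x=(x',z)$ and $r=|x'|$. We use flows which are symmetric about the axis
$r=0$ and the plane $z=0$. Then $\mathbf q$ has a single component $q$, and $\xi=q/r^{d-2}$ is transported. Near the
origin the flow resembles the hyperbolic flow $\dot r=hr$, $\dot z=-(d-1)hz$, which preserves $w=r^{d-1}z$. Suppose that
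$\xi\approx a(|x|)/w$ near the cone $r=z$, with $a>0$ slowly varying. The dyadic shell $|x|\sim R$ then adds about $a(R)$
to the strain at all smaller scales, so that
\begin{align*}
h(x)\approx\int_{|x|}^1a(R)\,\frac{dR}R .
\end{align*}
The deviation from a linear flow at the scale $|x|$ has a rate of size only $a(|x|)$, which is much smaller. Each shell
is thus a passive scalar in the anisotropic flow of the shells around it. We take $a(R)=\log(1/R)$. Then
$h\approx\log^2|x|$, and such a flow brings particles on the axis to the origin in finite time.

The same flow sweeps the shells away from the cone, so they have to be refilled by fluid coming down along the axis.
This fluid must start with $\xi\approx1/w$, that is $q\approx1/r$, up to slowly varying factors. Since $u$ is three
derivatives smoother than $q$, the initial velocity is almost $C^2$. In 3D, $1/r$ barely fails to be locally square
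integrable, which explains the exponent $3$.

\texttt{Step 1}: Summing the shells. We fix an explicit function $g(t,x)$, supported near the cone on the shells
$L(t)\lesssim|x|\lesssim1$, where $L(t)\to0$ as $t\to T$. For every $\xi$ between $g/2$ and a suitable upper barrier,
the strain and the deviation from linearity have the sizes predicted above. The isolation of a hyperbolic main term by
symmetry and positivity goes back to Bahouri--Chemin \cite{BC} and Kiselev--\v Sver\'ak \cite{KS}. A collapsing lower
barrier was used for patches in \cite{KRYZ}.

\texttt{Step 2}: Flow decoupling. While $\log(r/z)$ changes by $N\gg1$ along a trajectory, $\log w$ changes by at most
about $\sqrt N$. This holds up to the time $T$.

\texttt{Step 3}: Choice of the datum. We do not prescribe $u_0$. Given a flow, we assign to each particle the largest
value of $g$ that it meets during $[0,T]$. This defines the smallest transported function above $g$. It satisfies the lower
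barrier by construction and the upper barrier by Step 2, so Schauder's theorem gives a solution. This step is the main new
ingredient, and it replaces any stability analysis of a blowup profile.

\section{Notation and preliminaries}
The substitution $u(t,x)=\alpha\tilde u(t,x/\alpha)$ changes $(\alpha,\nu)$ into $(1,\nu/\alpha^2)$. So we assume
$\alpha=1$ from now on. The notation $A_1\lesssim A_2$ means $A_1\le CA_2$, and $A_1\sim A_2$ means
$A_1\lesssim A_2\lesssim A_1$. In Sections \ref{sec:vel}--\ref{sec:main} the implied constants are absolute.
Sums over $R$ run over dyadic scales. The Leray projector is $\mathbb P$, and
$[u,\varphi]=(u\cdot\nabla)\varphi-(\varphi\cdot\nabla)u$.

In any dimension, $B$ denotes both $(1-\Delta)^{-1}$ and its kernel, which is a radial probability density. On $\R^n$ with
$n\ge5$, let $G$ be the kernel of $(-\Delta)^{-1}(1-\Delta)^{-1}$. In terms of the heat kernel $H_\tau$,
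\begin{align*}
B=\int_0^\infty e^{-\tau}H_\tau\,d\tau,\qquad G=\int_0^\infty(1-e^{-\tau})H_\tau\,d\tau .
\end{align*}
Both kernels are positive. Since $1-e^{-\tau}\sim\min(\tau,1)$, we have
\begin{align}
&|\nabla^jG(X)|\lesssim_j\min(|X|^{4-n-j},|X|^{2-n-j}),\qquad G(X)\gtrsim|X|^{4-n}\ \text{ for }|X|\le4,\label{G}\\
&B(X)\lesssim|X|^{2-n}e^{-|X|/2},\qquad|\nabla B(X)|\lesssim|X|^{1-n}.\label{B}
\end{align}

\subsection{Local wellposedness in $H^s$, $s>d/2+1$}\label{sec:lwp}
Since $\Delta u=u-v$, the first equation in \eqref{eq} says that
\begin{align}\label{weak}
\frac d{dt}\int v\cdot\varphi\,dx=\int v\cdot[u,\varphi]\,dx+\nu\int(u-v)\cdot\varphi\,dx
\end{align}
for all divergence-free $\varphi\in C_c^\infty(\R^d)$. Commuting $\Delta$ with $u\cdot\nabla$ gives the well-known
equivalent form
\begin{align}\label{uform}
\partial_tu+\mathbb P(u\cdot\nabla)u=-\mathbb PB\,\nabla\cdot\mathcal N+\nu(B-1)u,
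\end{align}
where $(\nabla\cdot\mathcal N)_i=\sum_k\partial_k\mathcal N_{ik}$ and
\begin{align*}
\mathcal N_{ik}=\sum_j\bigl(\partial_ku_j\,\partial_ju_i+\partial_ju_k\,\partial_ju_i-\partial_ku_j\,\partial_iu_j\bigr).
\end{align*}
For $s>d/2+1$ the space $H^{s-1}$ is an algebra, so the right side of \eqref{uform} is Lipschitz on bounded subsets of
$H^s$. The energy method for the Euler equation \cite{Ka,KP} therefore gives the known local theory: each divergence-free
$u_0\in H^s$ has a solution in $C([0,T_1];H^s)$, with $T_1>0$ bounded below in terms of $\|u_0\|_{H^s}$, $s$ and $\nu$. Testing the equation
with $u$ shows that $\|u\|_{H^1}$ does not increase. We use these two facts only for Theorem \ref{thmG}. We include the
short proof of uniqueness.

\begin{lem}\label{lem:uniq}
Two strong solutions with the same initial datum coincide.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:uniq}]
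Let $u,\tilde u\in C_tH^s$ with $s>d/2+1$, and put $y=u-\tilde u$. By \eqref{uform}, $y\in C^1_tH^1$. Choose $p>d$ with
$H^{s-2}\subset L^p$. Then $\|y\|_{2p/(p-2)}\lesssim\|y\|_{H^1}$. Take the $H^1$ inner product of the difference of the
two equations with $y$, and integrate by parts in the term containing $(\tilde u\cdot\nabla)y$. This gives
\begin{align*}
\frac d{dt}\|y\|_{H^1}^2\lesssim\bigl(\|\nabla u\|_\infty+\|\nabla\tilde u\|_\infty+\|\nabla^2u\|_p\bigr)\|y\|_{H^1}^2,
\end{align*}
and $y=0$ by Gronwall's inequality.
\end{proof}

\subsection{Symmetric flows}
Write $x=(x',z)\in\R^{d-1}\times\R$, $r=|x'|$ and $e_r=(x'/r,0)$. A vector field is \emph{symmetric} if it is equivariant
under $O(d-1)\times O(1)$. It then has the form $u^r(r,z)e_r+u^z(r,z)e_z$, with $u^r$ even and $u^z$ odd in $z$. For $d=3$
such a field is axisymmetric without swirl. We identify it with its restriction to the quadrant
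\begin{align*}
Q=\{(r,z):\ r>0,\ z>0\},\qquad d\mu=r^{d-2}\,dr\,dz .
\end{align*}
On $Q$ we use the functions
\begin{align*}
\rho=\sqrt{r^2+z^2},\qquad m=\min(r,z),\qquad\vt=\log(r/z),\qquad w=r^{d-1}z .
\end{align*}
They satisfy
\begin{align}\label{elem}
m\sim\rho e^{-|\vt|},\qquad m^2=rz\,e^{-|\vt|},\qquad m^d\le w\le\rho^d .
\end{align}

The Biot--Savart law is simplest after the usual lifting to a higher dimension. Put $n=d+4$, and regard a function on $Q$
as a function of $X=(X',X'')\in\R^{d+1}\times\R^3=\R^n$, with $r=|X'|$ and $z=|X''|$. Then $|X|=\rho$, and the Laplacian
of $\R^n$ acts as
\begin{align*}
\Delta_n=\partial_r^2+\frac dr\partial_r+\partial_z^2+\frac2z\partial_z .
\end{align*}
Given a function $\xi$ on $Q$, we define
\begin{align}\label{defs}
q=r^{d-2}\xi,\qquad f=\frac q{rz}=\frac{w\xi}{r^2z^2},\qquad h=G*f,\qquad\zeta=\frac{r^2z^2}w\,B*f,
\end{align}
with convolutions in $\R^n$, and the symmetric divergence-free field $u$ on $\R^d$ with components
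\begin{align}\label{BS}
u^r=r(h+z\partial_zh),\qquad u^z=-z\bigl((d-1)h+r\partial_rh\bigr).
\end{align}
Differentiation gives $\partial_ru^z-\partial_zu^r=-rz\Delta_nh$. The Laplacian of $\R^d$ acts on this component of the
curl as $\mathcal L=\partial_r^2+\frac{d-2}r\partial_r-\frac{d-2}{r^2}+\partial_z^2$, and
$\mathcal L(rzk)=rz\Delta_nk$ for any function $k$. Therefore, with $v=u-\Delta u$,
\begin{align}\label{curls}
\partial_rv^z-\partial_zv^r=r^{d-2}\xi,\qquad\partial_ru^z-\partial_zu^r=r^{d-2}\zeta\qquad\text{in }Q.
\end{align}

Our $q$ will be singular at the axis, and for $d=2$ not even locally integrable there. The next two lemmas show that this does no
harm.

\begin{lem}[Regularity of the velocity]\label{lem:reg}
Let $0<\eta<1/2$, and let $q$ be continuous on $Q$ with
\begin{align}\label{qbound}
|q|\le A\,r^{-1-\eta}(1+\rho)^{-4}.
\end{align}
Then $\|u\|_{W^{2,p}}+\|u\|_{H^s}\lesssim_{\eta,p,s}A$ for $2\le p<1/\eta$ and $s<\frac{d+3}2-\eta$. If $q$ vanishes for
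large $\rho$, then $\curl v$ has compact support in $\R^d$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:reg}]
Let $V(r,z)=-\int_r^\infty q(r',z)\,dr'$, extended to be odd in $z$. By \eqref{qbound} we have
$|V|\lesssim Ar^{-\eta}(1+\rho)^{-4}$, so $\|V\|_{L^p(\R^d)}\lesssim A$.

Assume first that $q\in C_c^\infty(Q)$. Then $V\in C_c^\infty(\R^d)$. The field $u$ is smooth, and by \eqref{G} it is
$O(|x|^{-d-1})$ together with its derivatives. By \eqref{curls}, $v$ and $Ve_z$ have the same curl. Hence
\begin{align}\label{vV}
v=\mathbb P(Ve_z),
\end{align}
and $\|u\|_{W^{2,p}}\lesssim\|v\|_p\lesssim A$.

For the $H^s$ bound, let $\phi_o$ denote the part of a function $\phi$ which is odd in $x'$. Then
$\|\phi_o/r\|_2\lesssim\|\phi\|_{H^1}$. This is Hardy's inequality when $d=2$, and Poincar\'e's inequality on circles when
$d=3$. By interpolation, $\|r^{-\sigma}\phi_o\|_2\lesssim\|\phi\|_{H^\sigma}$ for $0\le\sigma\le1$. The nonzero Cartesian
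components of $\curl v$ are $\pm qx_i/r$ with $i<d$, and they are odd in $x'$. So by duality
\begin{align*}
\|u\|_{H^{3-\sigma}}\lesssim\|v\|_2+\|\curl v\|_{H^{-\sigma}}\lesssim A+\|r^\sigma q\|_{L^2(\R^d)} .
\end{align*}
The last norm is $O(A)$ when $\frac{3-d}2+\eta<\sigma\le1$. This gives the stated range of $s$.

In general, take $q_k\in C_c^\infty(Q)$ which satisfy \eqref{qbound} with $2A$ in place of $A$ and converge to $q$ pointwise. By
dominated convergence, $f_k\to f$ in $L^1(\R^n)$ and $V_k\to V$ in $L^2(\R^d)$. Thus $u_k\to u$ in $L^1_{\rm loc}(Q)$, and
the bounds and \eqref{vV} pass to the limit. The last assertion follows from \eqref{vV}.
\end{proof}

\begin{lem}[Reduction to the quadrant]\label{lem:red}
Let $\xi$ be continuous on $[0,T']\times Q$, and let \eqref{qbound} hold for all $t\in[0,T']$. Assume that
\begin{align}\label{transport}
\partial_t\xi+(u\cdot\nabla)\xi=\nu(\zeta-\xi)
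\end{align}
in distributions on $(0,T')\times Q$. Then $u$ is a strong solution of \eqref{eq}, and
$u\in C([0,T'];H^s\cap W^{2,p})$ for $s$ and $p$ as in Lemma \ref{lem:reg}.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:red}]
Since $\frac{d+3}2-\eta>\frac d2+1$, Lemma \ref{lem:reg} shows that $u(t)$ is bounded in $C^1$ and $v(t)$ is bounded in
$L^2$. By symmetry, $|u^r|\lesssim r$ and $|u^z|\lesssim z$.

For a function $\Psi$ on $Q$, let $J\Psi$ be the symmetric field $r^{2-d}(\partial_z\Psi\,e_r-\partial_r\Psi\,e_z)$.
Because $u$ preserves $\mu$, we have $[u,J\Psi]=J(u\cdot\nabla\Psi)$. For $\Psi\in C^1_c(Q)$, \eqref{curls} gives
\begin{align*}
\int_Qv\cdot J\Psi\,d\mu=\int_Q\xi\Psi\,d\mu,\qquad\int_Qu\cdot J\Psi\,d\mu=\int_Q\zeta\Psi\,d\mu .
\end{align*}
Hence \eqref{transport} implies \eqref{weak}, integrated between any two times, for $\varphi=J\Psi$ with
$\Psi\in C_c^\infty(Q)$.

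Now let $\varphi\in C_c^\infty(\R^d)$ be any divergence-free field. Averaging $\varphi$ over $O(d-1)\times O(1)$ does not change
either side of \eqref{weak}, so we may assume that it is symmetric. Then $\varphi=J\Psi$ with
$\Psi=-\int_0^r\varphi^z(r',z)\,r'^{\,d-2}dr'$. This function vanishes for large $\rho$, and
\begin{align*}
|\Psi|\lesssim w,\qquad|u\cdot\nabla\Psi|=r^{d-2}|u^z\varphi^r-u^r\varphi^z|\lesssim w .
\end{align*}
Let $\beta_\kappa=\beta(r/\kappa)\beta(z/\kappa)$, where $\beta$ is smooth, $\beta=0$ on $[0,1]$ and $\beta=1$ on
$[2,\infty)$. The functions
\begin{align*}
\beta_\kappa\qquad\text{and}\qquad
u\cdot\nabla\beta_\kappa=\frac{u^r}r\,r\partial_r\beta_\kappa+\frac{u^z}z\,z\partial_z\beta_\kappa
\end{align*}
are $O(1)$ and have gradients $O(1/m)$, uniformly in $\kappa$. Since $r^{2-d}w/m\le\rho$, the fields
\begin{align*}
\varphi_\kappa=J(\beta_\kappa\Psi),\qquad
[u,\varphi_\kappa]=J(\beta_\kappa\,u\cdot\nabla\Psi+\Psi\,u\cdot\nabla\beta_\kappa)
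\end{align*}
are uniformly bounded and supported in a fixed ball. They equal $\varphi$ and $[u,\varphi]$ where $m>2\kappa$. Letting
$\kappa\to0$, we obtain \eqref{weak} for $\varphi$ by dominated convergence.

By \eqref{weak}, $v$ is Lipschitz in time with values in $H^{-1}$, so $u$ is Lipschitz with values in $H^1$. Interpolation
with the bounds of Lemma \ref{lem:reg} gives continuity in $H^s$. In particular $u$ is continuous in $H^2$, and a second
interpolation gives continuity in $W^{2,p}$.
\end{proof}

\section{Estimate of the velocity: summing the dyadic shells}\label{sec:vel}
Let $0<T\le1/4$. Define
\begin{align*}
\ell(\rho)=\log(e+\rho^{-1}),\qquad L(t)=\exp\bigl(-(T-t)^{-2}\bigr),\qquad\lambda(t,x)=\ell(\rho+L(t)),
\end{align*}
with $L(T)=0$. The functions $\ell$ and $L$ are decreasing, $\ell\ge1$, and
\begin{align}\label{ell}
\ell(\rho/a)\le\ell(\rho)+\log a,\qquad a\ge1 .
\end{align}
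Fix a continuous function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The lower barrier is
\begin{align*}
g(t,x)=\frac{\ell(\rho)}w\,\chi(2|\vt|)\,\chi(z)\,\chi\bigl(2L(t)/z\bigr).
\end{align*}
It is continuous on $[0,T]\times Q$, and
\begin{align}\label{suppg}
g(t,x)>0\quad\Longrightarrow\quad|\vt|<1,\quad z>L(t),\quad\rho<6 .
\end{align}
The upper barrier is a multiple of
\begin{align*}
\Xi(t,x)=\frac{e^{|\vt|/2}}w\,W(t,\rho),\qquad W(t,\rho)=\frac\rho{\rho+L(t)}\cdot\frac{\ell(\rho+L(t))}{(1+\rho)^6}.
\end{align*}
Note that $W(t,\rho)\le\overline W(\rho):=\ell(\rho)(1+\rho)^{-6}$. Both $W$ and $\overline W$ change by a bounded factor
when $\rho$ is doubled.

For $K\ge1$, let $\mathcal K$ be the set of measurable functions $\xi$ on $[0,T)\times Q$ such that
\begin{align}\label{class}
\tfrac12g\le\xi\le K\,\Xi .
\end{align}
The constant $K$ will be fixed in Section \ref{sec:main}. For each $t$ we associate $f$, $h$, $\zeta$ and $u$ to $\xi(t)$ by
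\eqref{defs} and \eqref{BS}.

\begin{lem}\label{lem:vel}
There is an absolute constant $c_0>0$ such that for $\xi\in\mathcal K$ we have $h\ge0$, $\zeta\ge0$, and
\begin{align}
&c_0\lambda^2\le h+1\lesssim K\lambda^2,\qquad\rho|\nabla h|\lesssim K\lambda,\label{hbound}\\
&\zeta\lesssim K\min(m^2,1)\,\frac{e^{|\vt|/2}}w\,\overline W(\rho).\label{zbound}
\end{align}
On each compact subset of $Q$, the functions $u$ and $\zeta$ are bounded and Lipschitz in $x$, uniformly in $t$ and in
$\xi\in\mathcal K$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:vel}]
The signs are clear. By \eqref{class},
\begin{align*}
0\le f\le K\Omega W,\qquad\Omega:=\frac{e^{|\vt|/2}}{r^2z^2}\sim\rho^{-3/2}m^{-5/2}.
\end{align*}
Fix $X\in\R^n$ with $r,z>0$. In the rest of the proof $\rho$, $m$ and $\lambda$ are evaluated at $X$. We have $5/2<3\le d+1$. So the
averages of $|Y'|^{-5/2}$ and $|Y''|^{-5/2}$ over the ball $|Y-X|\le R$ are $O((R+r)^{-5/2})$ and $O((R+z)^{-5/2})$,
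respectively. Together with the homogeneity of $\Omega$, this gives
\begin{align}
&\int_{|Y-X|\le R}\Omega\,dY\lesssim\rho^{-3/2}R^{d+4}(R+m)^{-5/2},\qquad R\le\rho/2,\label{near}\\
&\int_{R/2<|Y|\le R}\Omega\,dY\lesssim R^d,\qquad R>0.\label{shell}
\end{align}
We split each convolution into the ball $|Y-X|\le\rho/2$ and its complement. On the complement,
$|X-Y|\ge\max(\rho/2,|Y|/3)$.

\underline{Upper bounds for $h$ and $\nabla h$}. Let $j=0,1$. By \eqref{G}, \eqref{near} and \eqref{shell},
\begin{align*}
K^{-1}|\nabla^jh|\lesssim\lambda\rho^{-3/2}\sum_{R\le\rho/2}R^{3/2-j}+\sum_R\frac{R^d\,W(t,R)}{(\rho+R)^{d+j}} .
\end{align*}
The first term is $O(\lambda\rho^{-j})$. For $R\le\rho$, \eqref{ell} gives $W(t,R)\le\lambda+\log(\rho/R)$, so these $R$ also
contribute $O(\lambda\rho^{-j})$. The remaining $R$ contribute at most
\begin{align*}
\lambda\sum_{R>\rho}R^{-j}\,\frac R{R+L}\,(1+R)^{-6}.
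\end{align*}
This is $O(\lambda/\rho)$ for $j=1$ and $O(\lambda^2)$ for $j=0$.

\underline{Lower bound for $h$}. Since $h\ge0$, we may assume $\rho+L\le1/4$. Consider the points $Y$ with
$|\vt(Y)|\le1/2$ and $2(\rho+L)\le|Y''|\le1$. There $f(Y)\gtrsim\ell(|Y|)|Y|^{-4}$ by \eqref{class}, and
$|X-Y|\le2|Y|\le4$. So \eqref{G} gives
\begin{align*}
h(X)\gtrsim\int_{2(\rho+L)}^1\ell(\tau)\,\frac{d\tau}\tau\gtrsim\lambda^2 .
\end{align*}

\underline{Estimate of $\zeta$}. The same splitting, now with \eqref{B}, gives
\begin{align*}
K^{-1}B*f&\lesssim\overline W(\rho)\rho^{-3/2}\sum_R\frac{R^2e^{-R/4}}{(R+m)^{5/2}}
+e^{-\rho/4}\sum_R\frac{R^d\,\overline W(R)}{(\rho+R)^{d+2}}\\
&\lesssim\overline W(\rho)\rho^{-3/2}\min(m^{-1/2},m^{-5/2})+e^{-\rho/4}\rho^{-2}\ell(\rho).
\end{align*}
Since $m\le\rho$, the first term on the last line dominates the second. It is comparable to
$\min(m^2,1)\,\Omega\overline W$, which proves \eqref{zbound}.

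Finally, $f\le K\Omega\overline W$. This majorant is bounded near $X$, and it is in $L^1(\R^n)$ by \eqref{shell}. The kernels
$\nabla^jG$ for $j\le2$ and $\nabla^jB$ for $j\le1$ are integrable near the origin and bounded away from it. This proves the
last assertion.
\end{proof}

\section{Decoupling of the flow map}
Let $\xi\in\mathcal K$, and let $x(t)=(r(t),z(t))$ be an absolutely continuous solution of $\dot x=u(t,x)$ in $Q$. By
\eqref{BS},
\begin{align*}
\frac{\dot r}r=h+z\partial_zh,\qquad-\frac{\dot z}z=(d-1)h+r\partial_rh,\qquad
\frac{\dot w}w=(d-1)z\partial_zh-r\partial_rh .
\end{align*}
The main term $h$ has dropped out of the last identity. By \eqref{hbound} and Young's inequality, there is a constant $C_K$,
depending only on $K$, such that
\begin{align}\label{rates}
\frac{c_0}2\lambda^2-C_K\le\frac{u^r}r\le C_K\lambda^2,\qquad
\frac{c_0}2\lambda^2-C_K\le-\frac{u^z}z\le C_K\lambda^2,\qquad\Bigl|\frac{\dot w}w\Bigr|\le C_K\lambda .
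\end{align}

\begin{lem}[Control of the flow map]\label{lem:flow}
Let $T$ be small enough, depending only on $K$. The trajectory through any $(t_0,x_0)\in[0,T)\times Q$ is unique and is
defined on $[0,T]$. It stays in a compact subset of $Q$ which does not depend on $\xi\in\mathcal K$. Moreover:
\begin{enumerate}
\item For $0\le t_1\le t_2\le T$,
\begin{align}
&r(t_2)\ge\tfrac12r(t_1),\qquad\vt(t_2)\ge\vt(t_1)-1,\label{mono}\\
&\Bigl|\log\frac{w(t_2)}{w(t_1)}\Bigr|\le\sqrt{1+|\vt(t_2)-\vt(t_1)|}.\label{drift}
\end{align}
\item If $\rho\ge2$ at some time, then $\rho\ge1$ on $[0,T]$, and each of $r$ and $z$ varies by at most a factor $2$ on
$[0,T]$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
Assume $8C_KT\le1$ and $C_K^2T\le c_0$. Local existence and uniqueness follow from Lemma \ref{lem:vel}. As long as the
trajectory exists, \eqref{rates} gives $r(t_2)\ge e^{-C_KT}r(t_1)$ and
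\begin{align*}
\vt(t_2)-\vt(t_1)\ge c_0\int_{t_1}^{t_2}\lambda^2\,dt-1 .
\end{align*}
This proves \eqref{mono}. By \eqref{rates} and the Cauchy--Schwarz inequality,
\begin{align*}
\Bigl|\log\frac{w(t_2)}{w(t_1)}\Bigr|\le C_K\sqrt T\Bigl(\int_{t_1}^{t_2}\lambda^2\,dt\Bigr)^{1/2},
\end{align*}
and \eqref{drift} follows.

For $t\le t_0$ we have $\lambda\le\ell(L(t_0))$. For $t\ge t_0$ we have $\lambda\le\ell(r(t_0)/2)$ by \eqref{mono}. Thus
$\log r$ and $\log z$ have derivatives bounded independently of $\xi$, and the trajectory extends to $[0,T]$ inside a
fixed compact set.

Finally, while $\rho\ge1$ we have $\lambda\le2$. During that time $\log r$ and $\log z$ vary by at most
$4C_KT\le1/2<\log2$. A continuity argument gives (2).
\end{proof}

The inner radius $L(t)$ was chosen to shrink more slowly than the fluid near it. As a result, the particles which
are needed later have not yet entered the core.

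\begin{lem}[The core stays empty]\label{lem:core}
Let $T$ be small enough, depending only on $K$. If a trajectory satisfies $g(t',x(t'))>0$ for some $t'\in[0,T]$, then
\begin{align*}
L(t)/8\le\rho(t)\le12,\qquad0\le t\le T .
\end{align*}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:core}]
The upper bound follows from \eqref{suppg} and Lemma \ref{lem:flow}(2). For $t\ge t'$, \eqref{mono} and \eqref{suppg}
give $r(t)\ge L(t')/(2e)\ge L(t)/8$.

On $[0,t']$ we have $\vt\le2$ by \eqref{mono}, and hence $\rho\le8z$. Consider a time $t<t'$ at which $z<L$. Then
$\lambda\ge\log\frac1{9L}\ge\frac12(T-t)^{-2}$. So for almost every such $t$, \eqref{rates} gives
\begin{align*}
\frac d{dt}\log\frac zL\le-\frac{c_0}8(T-t)^{-4}+C_K+2(T-t)^{-3}<0,
\end{align*}
provided $T$ is small. Thus if $z<L$ at some time before $t'$, this inequality persists on the rest of $[0,t')$. Then $z(t')\le L(t')$,
contrary to \eqref{suppg}. Therefore $z\ge L$ on $[0,t']$.
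\end{proof}

\section{The main argument: construction of the solution}\label{sec:main}
Let $\xi\in\mathcal K$. For $(t,x)\in[0,T)\times Q$, let $x(\cdot)$ be the trajectory with $x(t)=x$, and define
\begin{align}
&\xi^\flat(t,x)=\max_{0\le t'\le T}g(t',x(t')),\notag\\
&(\Theta\xi)(t,x)=e^{-\nu t}\xi^\flat(t,x)+\nu\int_0^te^{-\nu(t-t')}\zeta(t',x(t'))\,dt' .\label{Theta}
\end{align}
Trajectories depend continuously on $(t,x)$, so both functions are continuous on $[0,T)\times Q$. The function
$\xi^\flat$ is constant along trajectories, and $\xi^\flat\ge g$. In the next two proofs a prime indicates evaluation at
$x(t')$, and unprimed quantities are evaluated at $x$. We assume that $T$ is as small as Lemmas \ref{lem:flow} and
\ref{lem:core} require.

\begin{lem}\label{lem:flat}
We have
\begin{align}\label{flat}
\xi^\flat(t,x)\lesssim\frac{\ell(\rho)}w\,e^{2\sqrt{|\vt|}}\,\mathbf 1_{\{L(t)/8\le\rho\le12\}} .
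\end{align}
In particular $\xi^\flat\le C_0\,\Xi$, where $C_0$ is an absolute constant which does not depend on $K$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
Suppose that $\xi^\flat(t,x)=g(t',x(t'))>0$. Lemma \ref{lem:core} gives the restriction on $\rho$. Since $|\vt'|<1$,
\eqref{drift} gives $w'\gtrsim we^{-\sqrt{|\vt|}}$. By \eqref{elem},
\begin{align*}
\rho'\ge(w')^{1/d}\gtrsim me^{-\sqrt{|\vt|}}\gtrsim\rho e^{-2|\vt|}.
\end{align*}
So \eqref{ell} yields $\ell(\rho')\lesssim(1+|\vt|)\ell(\rho)\lesssim e^{\sqrt{|\vt|}}\ell(\rho)$. Now \eqref{flat} follows
from $g(t',x(t'))\le\ell(\rho')/w'$. For the last claim, observe that $e^{2\sqrt{|\vt|}}\lesssim e^{|\vt|/2}$, and that
$\ell(\rho)\lesssim W(t,\rho)$ when $L(t)/8\le\rho\le12$.
\end{proof}

\begin{lem}[The viscous term]\label{lem:visc}
For $0\le t'\le t$ we have $\zeta(t',x(t'))\lesssim K\,\Xi(t,x)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:visc}]
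Case 1: the trajectory meets $\{\rho\ge2\}$. By Lemma \ref{lem:flow}(2), we have $r'\sim r$, $z'\sim z$ and $\rho\ge1$. Then
$\overline W(\rho')\sim W(t,\rho)$, and the claim follows from \eqref{zbound}.

Case 2: the trajectory stays in $\{\rho<2\}$. By \eqref{elem},
\begin{align*}
(m')^2e^{|\vt'|/2}\ell(\rho')\lesssim m'e^{-|\vt'|/2}\rho'\ell(\rho')\lesssim(w')^{1/d}e^{-|\vt'|/2}.
\end{align*}
Hence $\zeta(t',x(t'))\lesssim K(w')^{1/d-1}e^{-|\vt'|/2}$ by \eqref{zbound}. Since $\sqrt{1+a}\le1+a/2$, \eqref{drift} gives
$|\log(w'/w)|\le1+(|\vt|+|\vt'|)/2$. Therefore
\begin{align*}
\zeta(t',x(t'))\lesssim Kw^{1/d-1}e^{|\vt|/2}\le K\,\frac{e^{|\vt|/2}}w\,\rho .
\end{align*}
It remains to note that $\rho\lesssim W(t,\rho)$ for $\rho<2$.
\end{proof}

We can now fix the parameters. By \eqref{suppg}, $g\lesssim\Xi$. Choose an absolute constant $K\ge2C_0$ such that
$g\le K\Xi$. Then $\mathcal K$ is not empty.

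\begin{prop}\label{prop:fix}
If $T$ is small enough, depending only on $\nu$, then there is $\xi\in\mathcal K$ with $\Theta\xi=\xi$. This function is
continuous on $[0,T)\times Q$ and solves \eqref{transport}.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:fix}]
\texttt{Step 1}: Invariance. Let $\nu T$ be small. Since $\zeta\ge0$, we have $\Theta\xi\ge e^{-\nu T}g\ge g/2$. By Lemmas
\ref{lem:flat} and \ref{lem:visc},
\begin{align*}
\Theta\xi\le(C_0+C\nu TK)\,\Xi\le K\,\Xi .
\end{align*}
Thus $\Theta$ maps $\mathcal K$ to itself.

\texttt{Step 2}: Compactness. Identify functions which agree almost everywhere, and give $\mathcal K$ the norm
$\|f\|_{L^1((0,T)\times\R^n)}$. The upper barrier is integrable by \eqref{shell}. So $\mathcal K$ is closed and convex, and it
is weakly sequentially compact by the Dunford--Pettis theorem. We claim that if $\xi_k\to\xi$ weakly in $\mathcal K$, then
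$\Theta\xi_k\to\Theta\xi$ in norm.

Fix $X$ with $r,z>0$. The kernels $G(X-\cdot)$, $\nabla G(X-\cdot)$ and $B(X-\cdot)$ are integrable against the common majorant
$K\Omega\overline W$ of the $f_k$. After truncating them, the weak convergence gives
\begin{align*}
\int_I(u_k-u)(\tau,x)\,d\tau\to0,\qquad\int_I(\zeta_k-\zeta)(\tau,x)\,d\tau\to0
\end{align*}
for each $x\in Q$ and each interval $I\subset[0,T]$.

Now fix $(t,x)$, and let $x_k(\cdot)$ and $x(\cdot)$ be the trajectories of $u_k$ and $u$ through this point. They all lie in
one compact rectangle in $Q$. On it the $u_k$ and $\zeta_k$ are uniformly bounded and uniformly Lipschitz. Approximating
$x(\cdot)$ by step functions, we find that
\begin{align*}
\int_t^{t'}(u_k-u)(\tau,x(\tau))\,d\tau\to0\quad\text{uniformly in }t'\in[0,T].
\end{align*}
Gronwall's inequality then shows that $x_k\to x$ uniformly on $[0,T]$. As $g$ is continuous,
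$\xi_k^\flat(t,x)\to\xi^\flat(t,x)$. The integral in \eqref{Theta} converges by the same approximation by step functions.
So $\Theta\xi_k\to\Theta\xi$ pointwise, and in norm by dominated convergence.

\texttt{Step 3}: Conclusion. By Step 2, $\Theta$ is continuous in norm and has relatively compact image. Schauder's theorem
gives a fixed point $\xi$, which we identify with its continuous representative $\Theta\xi$. By \eqref{Theta},
\begin{align*}
\frac d{dt}\xi(t,x(t))=\nu(\zeta-\xi)(t,x(t))
\end{align*}
along every trajectory. For $t<T$ the flow maps $Q$ onto itself, is locally bi-Lipschitz and preserves $\mu$. Hence
\eqref{transport} holds in distributions.
\end{proof}

\section{Proof of Theorem \ref{thm3D} and Theorem \ref{thm2D}}
The upper barrier $K\Xi$ is too weak to give the regularity that we need. For $t<T$ the fixed point obeys a better bound,
which comes from the square root in \eqref{drift}.

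\begin{lem}\label{lem:better}
Let $\xi$ be given by Proposition \ref{prop:fix}. For every $T'<T$ and every $0<\eta<1/2$ there is a constant $A$ such that
\eqref{qbound} holds for $0\le t\le T'$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:better}]
Constants in this proof may depend on $T$, $T'$ and $\eta$. On $[0,T']$ we have $\lambda\le\ell(L(T'))$. By \eqref{rates}, $r$
and $z$ vary by bounded factors along any trajectory during this time interval.

Let $t\le T'$, and suppose that $\xi^\flat(t,x)=g(t',x(t'))>0$. If $t'\le t$, then $|\vt|\lesssim1$ by the previous
observation. If $t'>t$, then $\vt\le2$ by \eqref{mono}. In both cases $r\lesssim z$. So Lemma \ref{lem:core} gives
$z\sim\rho\sim1$, and \eqref{flat} gives
\begin{align*}
r^{d-2}\xi^\flat\lesssim r^{-1}e^{2\sqrt{|\log r|}}\,\mathbf 1_{\{\rho\le12\}}\lesssim r^{-1-\eta}(1+\rho)^{-4}.
\end{align*}
For the integral in \eqref{Theta}, the same observation allows us to use the right side of \eqref{zbound} at $x$ instead of
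$x(t')$. By \eqref{elem},
\begin{align*}
r^{d-2}\zeta(t',x(t'))\lesssim\frac{m^2e^{|\vt|/2}}{rz}\,\overline W(\rho)\le\overline W(\rho)
\lesssim r^{-1-\eta}(1+\rho)^{-4}.
\end{align*}
Since $\xi=\Theta\xi\ge0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3D} and Theorem \ref{thm2D}]
Let $u$ be the velocity of the fixed point, and let $u_0=u(0)$. By Lemma \ref{lem:better}, we may apply Lemma \ref{lem:red}
for every $T'<T$ and every small $\eta>0$. Hence $u$ is a strong solution on $[0,T)$, and
\begin{align*}
u\in C([0,T);H^s\cap W^{2,p}),\qquad s<\tfrac{d+3}2,\quad2\le p<\infty .
\end{align*}
By \eqref{flat}, $\xi(0)=\xi^\flat(0)$ vanishes for $\rho>12$. So $\mathbf q_0$ has compact support by Lemma \ref{lem:reg}.
This proves (1) and (2).

Since $u(t)$ is symmetric and $C^1$, the quantity $\partial_1u_1(t,0)$ is the limit of $u^r/r$ as $r=z\to0$. In this limit $\lambda$ tends to
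$\ell(L(t))\sim(T-t)^{-2}$. Thus \eqref{rates} gives \eqref{rate} when $T$ is small. A strong solution on $[0,T]$ would have
bounded gradient, and by Lemma \ref{lem:uniq} it would agree with $u$ on $[0,T)$. This is impossible, and (3) follows.
\end{proof}

\section{Proof of Theorem \ref{thmG}}
In this section $d=3$. All velocities are axisymmetric without swirl, and no symmetry in $z$ is assumed. Then
$\mathbf q=-q\,e_\theta$ with $q=\partial_rv^z-\partial_zv^r$, and $u=\curl(-\Delta)^{-1}B\mathbf q$. We regard $\xi=q/r$ as
a function of $X=(X',z)\in\R^4\times\R$. The computation which gave \eqref{curls} now gives
\begin{align}\label{5D}
\frac{u^r}r=\partial_z(G*\xi),\qquad B\mathbf q=-r\,(B*\xi)\,e_\theta,
\end{align}
with convolutions in $\R^5$. Note that $\|\mathbf q/r\|_{L^1(\R^3)}$ is a constant multiple of $\int_{\R^5}|\xi|r^{-2}dX$.
The role of this norm was recognized in \cite{JNTX}.

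\begin{lem}\label{lem:urr}
For $\mathbf q\in L^2(\R^3)$ of the above form,
\begin{align*}
\|u^r/r\|_\infty\lesssim\|\mathbf q/r\|_1,\qquad\|u^r/r\|_\infty\lesssim\|\mathbf q\|_{5/3},\qquad
\|(B\mathbf q)/r\|_1\le\|\mathbf q/r\|_1 .
\end{align*}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:urr}]
By density we may assume that $q$ is smooth and compactly supported in $\{r>0\}$. By \eqref{G},
$|\nabla G(X-Y)|\lesssim|X'-Y'|^{-2}$. By Newton's theorem in $\R^4$, the average of $|X'-Y'|^{-2}$ over the sphere $|Y'|=a$ is at
most $a^{-2}$. So \eqref{5D} gives the first inequality.

The second follows from $|u^r/r|\le\|\nabla u\|_\infty$, the embedding $W^{2,5/3}(\R^3)\subset L^\infty$, and the
Calder\'on--Zygmund estimate $\|\nabla u\|_{W^{2,5/3}}\lesssim\|\mathbf q\|_{5/3}$.

For the third, $r^{-2}$ is superharmonic on $\R^5$ and $B$ is a radial probability density. Thus $B*r^{-2}\le r^{-2}$, and
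we conclude by \eqref{5D} and Fubini's theorem.
\end{proof}

An $L^2$ bound on $\mathbf q_0$ misses the condition $\mathbf q_0/r\in L^1$ only by a logarithm. We use this to split the datum.
A logarithmic estimate in the same spirit handles an endpoint case for the Euler equation in \cite{SWZ}.

\begin{proof}[Proof of Theorem \ref{thmG}]
Let $u\in C([0,T_*);H^3)$ be the maximal solution. By uniqueness it is axisymmetric without swirl. Equation \eqref{q3}
becomes
\begin{align}\label{lin}
\partial_t\mathbf q+(u\cdot\nabla)\mathbf q=\frac{u^r}r\,\mathbf q+\nu(B-1)\mathbf q .
\end{align}
Put $I(t)=\int_0^t\|u^r/r\|_\infty\,d\tau$, and view \eqref{lin} as a linear equation with the given Lipschitz field $u$. It
is uniquely solvable in $L^2$ by iterating Duhamel's formula along the flow. The operator $B$ is a contraction on $L^p$. By
Lemma \ref{lem:urr} it is also a contraction for the norm $\|\mathbf q/r\|_1$. Division by $r$ removes the stretching term. So every
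solution $\tilde{\mathbf q}$ of \eqref{lin} of the form $-\tilde q(t,r,z)e_\theta$ obeys
\begin{align}\label{linest}
\|\tilde{\mathbf q}(t)\|_p\le e^{I(t)}\|\tilde{\mathbf q}(0)\|_p,\qquad
\|\tilde{\mathbf q}(t)/r\|_1\le\|\tilde{\mathbf q}(0)/r\|_1 .
\end{align}

For $0<\kappa\le1$ write $\mathbf q=\mathbf q^1+\mathbf q^2$, where $\mathbf q^1$ and $\mathbf q^2$ solve \eqref{lin} with
data $\mathbf q_0\mathbf 1_{\{r\le\kappa\}}$ and $\mathbf q_0\mathbf 1_{\{r>\kappa\}}$. Since $\mathbf q_0\in L^2$ has compact
support, H\"older's inequality gives
\begin{align*}
\|\mathbf q^1(0)\|_{5/3}\le C\kappa^{1/5},\qquad\|\mathbf q^2(0)/r\|_1\le C\sqrt{1+\log(1/\kappa)},
\end{align*}
with $C=C(u_0)$. By Lemma \ref{lem:urr} and \eqref{linest},
\begin{align*}
I'(t)\le Ce^{I(t)}\kappa^{1/5}+C\sqrt{1+\log(1/\kappa)}
\end{align*}
for every $t<T_*$ and every $\kappa$. The choice $\kappa=e^{-5I(t)}$ yields $I'\le C\sqrt{1+I}$, and so
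$I(t)\le C(1+t^2)$. Finally,
\begin{align*}
\|u(t)\|_{H^3}\lesssim\|u(t)\|_{H^1}+\|\mathbf q(t)\|_2\le\|u_0\|_{H^1}+e^{I(t)}\|\mathbf q_0\|_2 .
\end{align*}
Hence $T_*=\infty$, and the stated bound holds.
\end{proof}

\end{document}
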